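\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\leT}{\leq_{\mathrm{T}}}
\newcommand{\pre}{\sqsubseteq}

\begin{document}
\title{Data Processing, Dimension, and Minimal Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The data processing inequalities for dimension and mutual dimension, and their reverses, concern computable functions that satisfy a Lipschitz or similar condition. We ask what can be said with no such condition. Our main theorem gives, for every computable $s\in[0,n]$, a noncomputable point $x\in\R^n$ of dimension $s$ at which \emph{every} computable $f:\R^n\to\R^k$ has two properties: $dim(f(x))\leq\frac{k}{n}dim(x)$, and either $f(x)$ is computable or $x$ can be computed from $f(x)$. These points form a set of Hausdorff dimension $s$. In particular, there are minimal Turing degrees of dimension $1$ and of every computable dimension below $1$, and the reals of minimal degree have Hausdorff dimension $1$. This answers questions left open by work of Greenberg and Miller and of Khan and Miller, and it strengthens Miller's theorem that computation cannot always increase dimension. It also shows that a point of full dimension need not compute two independent noncomputable points, for any nontrivial notion of independence that survives all computable processing.
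\end{abstract}

\section{Introduction}

Algorithmic information theory gives each point $x\in\R^n$ a \emph{dimension} and a \emph{strong dimension} \cite{Lutz03,AHLM07}. If $K_r(x)$ is the number of bits needed to describe $x$ to within $2^{-r}$, then these are
\[
dim(x)=\liminf_{r\to\infty}\frac{K_r(x)}{r},\qquad Dim(x)=\limsup_{r\to\infty}\frac{K_r(x)}{r}
\]
\cite{Mayo02,AHLM07,LutMay08}. Their versions relative to an oracle $A$ determine classical fractal dimensions. In particular, the point-to-set principle of J.~Lutz and N.~Lutz \cite{LutLut18} says that every $E\subseteq\R^n$ has Hausdorff dimension
\begin{equation}\label{pts}
dim_H(E)=\min_{A\subseteq\N}\ \sup_{x\in E}\ dim^A(x).
\end{equation}

Case and Lutz \cite{CasLut15} studied what happens to the information in a point when a computable function is applied to it. They introduced the \emph{mutual dimensions} $mdim(x:y)$ and $Mdim(x:y)$, which measure the density of the information common to $x$ and $y$. Their data processing inequality says that a computable Lipschitz function does not increase these quantities, or dimension itself. Their reverse inequality says that a computable co-Lipschitz function does not decrease them. Some hypothesis of this kind is needed, as they showed using a space-filling curve. A general computable function may read its input to very high precision before it produces a few bits of output, so it can move information freely from one scale to another.

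There are two basic questions about the extent of this freedom. Suppose that $dim(x)>0$.
\begin{enumerate}
\item Can the information in $x$ always be \emph{concentrated}? That is, must $x$ compute reals whose dimensions are close to $1$?
\item Can the information in $x$ always be \emph{divided}? That is, must $x$ compute a point that is not computable, but from which $x$ cannot be recovered?
\end{enumerate}
Miller \cite{Mill11} answered the first question by constructing a real of dimension $\frac12$ that computes no real of larger dimension. Greenberg and Miller \cite{GreMil11} found a real of dimension $1$ that computes no random real, and Hudelson \cite{Hude14} extended Miller's theorem to nonlinear bounds on complexity.

The second question asks whether a point of positive dimension can have \emph{minimal Turing degree}. A random point cannot, because the two coordinates of a random point in the plane do not compute each other. Mutual dimension suggests the same answer for points of full dimension: if $dim(u,v)=2$, then $dim(u)=dim(v)=1$ and $Mdim(u:v)=0$. Minimal degrees have been known since Spector \cite{Spec56}, and several constructions have given them a certain amount of information. Downey and Greenberg \cite{DowGre08} built one of strong dimension $1$. Kumabe and Lewis \cite{KumLew09} built one that contains a diagonally noncomputable function, as any degree of positive dimension must. Khan and Miller \cite{KhaMil17} made this function diagonally noncomputable relative to a given oracle, and Liu \cite{Liu20} lowered the bound on its growth. None of these constructions gives positive dimension. This line of work \cite{GreMil11,KhaMil17} left open both the second question and its classical counterpart, which asks for the Hausdorff dimension of the set of reals of minimal degree.

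We settle both problems. In fact, we show that concentration and division can fail at the same point, in every computable dimension. Our main theorem (Theorem \ref{main}) gives, for each computable $s\in[0,n]$, a noncomputable $x\in\R^n$ with $dim(x)=s$ such that every computable $f:\R^n\to\R^k$ satisfies
\begin{equation}\label{intro1}
dim(f(x))\leq\frac{k}{n}\,dim(x)
\end{equation}
and
\begin{equation}\label{intro2}
f(x)\text{ is computable}\quad\text{or}\quad x\text{ is computable from }f(x).
\end{equation}
For $k=n$, (\ref{intro1}) is the data processing inequality for dimension with no Lipschitz hypothesis. Property (\ref{intro2}) says that processing either destroys all the information in $x$ or destroys none of it. Both properties hold for partial computable functions as well.

We derive the main theorem from a sharper statement about binary sequences (Theorem \ref{seq}). Given a computable lower bound $\varphi$ subject to mild conditions, we find a sequence of minimal degree whose prefixes of length $r$ all have complexity at least $\varphi(r)$. No sequence computable from it eventually exceeds this bound by more than a prescribed, arbitrarily slowly growing, computable amount. The difference $r-\varphi(r)$ may also grow as slowly as we like, although it cannot be bounded. The theorems of Miller and of Greenberg and Miller quoted above are special cases.

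We construct the sequence by forbidding a growing set of prefixes. This set is kept small with respect to a measure that is computable along the permitted strings. It remains small when the measure is multiplied by a slowly growing factor, and this margin is a budget that can be cut into infinitely many parts. To make a computation reversible, we color its long outputs at random with $m$-bit strings, and we keep only the inputs whose first $m$ bits equal the color of their output. This multiplies the measure by about $2^m$, but the cost can be postponed to a precision at which one part of the budget covers it.

Several ingredients have earlier sources. The alternative between a computable output and a recoverable input is Spector's \cite{Spec56}. Delayed splitting appears in Kumabe and Lewis \cite{KumLew09}, and forcing with small sets of strings that need not be enumerable appears in Khan and Miller \cite{KhaMil17}. Weighted covers are central in Miller \cite{Mill11}. Our use of network flows follows a standard proof of Frostman's lemma \cite{BisPer17}, and the coloring is a form of random binning \cite{SleWol73}. The earlier constructions of diagonally noncomputable minimal degrees use bushy trees, where separating outputs thins the tree at every level involved, by a factor that grows with the number of inputs to be separated. With measures the cost is paid only once, and this is what preserves dimension.

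Section 3 develops the small sets. In section 4 we show how to make the output of a computation compressible, and in section 5 we show how to make it trivial or reversible. We prove the main theorem in section 6. Section 7 gives applications to Hausdorff dimension, mutual dimension, and diagonal noncomputability.

\section{Preliminaries}

Logarithms are in base 2. Strings and sequences are binary, and $\lambda$ is the empty string. We write $\sigma\pre\tau$ if $\sigma$ is a prefix of $\tau$, allowing equality, and $X\uh r$ for the first $r$ bits of $X$. An \emph{order} is a computable, nondecreasing, unbounded function from $\N$ to $\N$. We abbreviate ``computably enumerable'' to c.e.

We write $K$ for prefix Kolmogorov complexity and $K^A$ for its relativization to $A$; see \cite{DowHir10}. We use the Kraft inequality $\sum_\sigma 2^{-K^A(\sigma)}\leq 1$ and the following standard bound. If an algorithm computes from $i$ a number $d_i$ and a list of at most $2^{d_i}$ strings, then each string $u$ on this list satisfies
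\begin{equation}\label{list}
K(u)\leq d_i+2\log(i+1)+O(1).
\end{equation}

A \emph{functional} is a total computable map $\Phi$ from strings to strings such that $\sigma\pre\tau$ implies $\Phi(\sigma)\pre\Phi(\tau)$. For a sequence $X$, the value $\Phi(X)$ is the limit of the strings $\Phi(X\uh r)$. It may be finite or infinite. The \emph{$\ell$-output} of a string $\tau$ is $\Phi(\tau)\uh\ell$. It is defined only if $|\Phi(\tau)|\geq\ell$, and the same terminology applies to sequences. We have $Y\leT X$ if and only if $Y=\Phi(X)$ for some functional $\Phi$. A noncomputable $X$ has \emph{minimal degree} if every noncomputable $Y\leT X$ satisfies $X\leT Y$.

A sequence $X$ \emph{represents} a point $x\in\R^n$ if it is obtained by interleaving binary expansions of the coordinates of $x$ modulo $1$. In that case \cite{LutMay08}, for every oracle $A$,
\begin{equation}\label{rep}
dim^A(x)=n\liminf_{r\to\infty}\frac{K^A(X\uh r)}{r},
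\end{equation}
and $Dim^A(x)$ is given by the corresponding limit superior. The Turing degree of $x$ is the degree of $X$. If $f$ is a total or partial function that is computable in the sense of computable analysis and defined at $x$, then $f(x)\leT x$.

The only property of mutual dimension that we need is the following, from \cite[Theorem 5.1]{CasLut15}:
\begin{equation}\label{mdim}
\begin{split}
dim(u)+dim(v)-Dim(u,v)&\leq mdim(u:v)\leq Mdim(u:v)\\
&\leq Dim(u)+Dim(v)-dim(u,v).
\end{split}
\end{equation}

\section{Avoidable Sets of Strings}

We first specify the lower bounds on complexity that we will achieve.

\begin{definition}
A \emph{profile} is a computable function $\varphi:\N\to\N$ such that $\varphi(0)=0$, each increment $\varphi(r+1)-\varphi(r)$ is $0$ or $1$, and both $\varphi(r)$ and $r-\varphi(r)$ are unbounded.
\end{definition}

Throughout sections 3--5 we fix a profile $\varphi$ and an order $h$, and we write $G(r)=r-\varphi(r)$. Thus $G(r)$ is the number of bits that we can afford to lose by precision $r$. We also fix a computable sequence $0=r_0<r_1<\cdots$ such that, for all $i$,
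\begin{equation}\label{ri}
G(r_{i+1})>G(r_i)\quad\text{and}\quad h(r_{i+1})\geq G(r_i)+i.
\end{equation}

\begin{definition}
A \emph{budget} is an infinite computable set $Z\subseteq\N$. The share of $G$ belonging to $Z$ is
\[
G_Z(r)=\sum_{i\in Z}\big[G(\min\{r,r_{i+1}\})-G(\min\{r,r_i\})\big].
\]
\end{definition}

Each $G_Z$ is an order with $G_Z(0)=0$ and increments at most $1$. We have $G_\N=G$, and $G_{J\cup J'}=G_J+G_{J'}$ when $J$ and $J'$ are disjoint. Also,
\begin{equation}\label{burst}
G_Z(r_{i+1})\geq G(r_{i+1})-G(r_i)\qquad\text{for all } i\in Z.
\end{equation}
Every budget can be partitioned into any finite number of budgets, or into a uniformly computable infinite sequence of budgets.

By a \emph{measure} we mean a Borel probability measure $\mu$ on sequences such that, for each string $\sigma$, the measure $\mu(\sigma)$ of the set of extensions of $\sigma$ is rational.

\begin{notation}
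Let $\mu$ and $\nu$ be measures, $C$ a set of strings, and $Z$ a budget.
\begin{enumerate}
\item If $\mu(\sigma)>0$, then $\mu_\sigma$ is $\mu$ conditioned on extending $\sigma$.
\item $N(\mu)=\{\sigma\mid\mu(\sigma)=0\}$.
\item The \emph{weight} of $C$ is $w(C;\mu,Z)=\sum_{\rho\in C}\mu(\rho)\,2^{G_Z(|\rho|)}$.
\item $\nu\preceq_{c,Z}\mu$ means that $\nu(\rho)\leq c\,2^{G_Z(|\rho|)}\mu(\rho)$ for all strings $\rho$.
\item A string or sequence \emph{avoids} $C$ if it has no prefix in $C$. The closed set of sequences that avoid $C$ is $P(C)$.
\end{enumerate}
\end{notation}

The weight is monotone in $C$ and $Z$, and it is linear in $\mu$. The next fact is immediate from the definitions.

\begin{observation}\label{spend}
Let $J$ and $J'$ be disjoint budgets, and suppose that $\nu\preceq_{c,J}\mu$. Then $w(C;\nu,J')\leq c\,w(C;\mu,J\cup J')$ for every $C$. If also $\nu'\preceq_{c',J'}\nu$, then $\nu'\preceq_{cc',J\cup J'}\mu$.
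\end{observation}

\begin{definition}
A \emph{witness} for a set $C$ of strings is a triple $(\mu,T,Z)$ with the following properties.
\begin{enumerate}
\item $T$ is a c.e.\ set of strings that is closed under prefixes and contains every string that avoids $C$.
\item $\mu$ is a measure whose restriction to $T$ is a partial computable function.
\item $Z$ is a budget, and $w(C;\mu,Z)<1$.
\end{enumerate}
The set $C$ is \emph{avoidable} if it has a witness.
\end{definition}

No effectivity is required of $C$ itself. If $C$ is avoidable, then $P(C)$ has positive $\mu$-measure, so it is not empty.

Most of our changes to a witness will involve only finitely much data.

\begin{definition}
Let $(\mu,T,Z)$ be a witness for $C$. A \emph{sample} is a measure
\[
\nu=\sum_{\tau\in E}p(\tau)\,\mu_\tau,
\]
where $E$ is a finite prefix-free subset of $T\setminus N(\mu)$ and the masses $p(\tau)$ are positive rationals with sum $1$. We regard $E$ and $p$ as part of the sample, and we call $E$ its \emph{base}. A sample $\nu$ \emph{refines} a sample $\kappa$ if each base string of $\nu$ extends a base string of $\kappa$.
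\end{definition}

The measure $\mu$ is a sample with base $\{\lambda\}$, and every sample refines it.

\begin{observation}\label{samples}
Let $(\mu,T,Z)$ be a witness for $C$, let $\nu$ and $\kappa$ be samples, let $J$ be a budget, and let $c$ be a positive integer.
\begin{enumerate}
\item The samples can be computably enumerated, and they are uniformly computable on $T$.
\item Every sequence that avoids $N(\nu)$ extends a base string of $\nu$.
\item If $C\subseteq D$ and $w(D;\nu,J)<1$, then $(\nu,T,J)$ is a witness for $D$ and for $D\cup N(\nu)$.
\item If $\nu$ refines $\kappa$, then $\nu\preceq_{c,J}\kappa$ holds provided that its defining inequality holds for all prefixes of base strings of $\nu$. It can therefore be decided from $\nu$, $\kappa$, $c$, and a program for $J$.
\end{enumerate}
\end{observation}

\begin{proof}
The first three statements follow from the definitions. For the fourth, a string that is incomparable with all base strings of $\nu$ has $\nu$-measure $0$. If $\rho$ extends a base string $\tau$ of $\nu$, then $\nu(\rho)=\nu(\tau)\mu_\tau(\rho)$ and $\kappa(\rho)=\kappa(\tau)\mu_\tau(\rho)$. Since $G_J$ is nondecreasing, the inequality at $\tau$ implies the inequality at $\rho$.
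\end{proof}

\begin{lemma}\label{localize}
For every avoidable $C$ and every $\epsilon\in(0,1)$, there is a witness $(\mu,T,Z)$ for $C$ with $w(C;\mu,Z)<\epsilon$.
\end{lemma}

\begin{proof}
Let $(\mu,T,Z)$ be any witness, and let $w=w(C;\mu,Z)$. Choose $m$ so that the strings in $C$ longer than $m$ have total weight less than $\epsilon(1-w)$. Let $S$ be the set of strings of length $m$ that avoid $C$ and have positive measure. Their total measure is at least $1-w$. For $\sigma\in S$, only strings longer than $m$ contribute to $w(C;\mu_\sigma,Z)$, so
\[
\sum_{\sigma\in S}\mu(\sigma)\,w(C;\mu_\sigma,Z)<\epsilon(1-w).
\]
Hence $w(C;\mu_\sigma,Z)<\epsilon$ for some $\sigma\in S$, and $(\mu_\sigma,T,Z)$ is the required witness.
\end{proof}

The next lemma says that a given behavior of a functional can be either produced by a sample or excluded by a set of small weight.

\begin{lemma}[flow lemma]\label{flow}
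Let $(\mu,T,Z)$ be a witness for $C$, let $\sigma\in T\setminus N(\mu)$, and let $\Phi$ be a functional. Let $J$ be a budget, let $c$ and $k$ be positive integers, and let $U\subseteq\{0,1\}^\ell$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item There is a sample $\nu\preceq_{c,J}\mu_\sigma$ whose base strings extend $\sigma$ and have $\ell$-outputs in $U$, such that the base strings with any one $\ell$-output have total mass at most $1/k$.
\item There are a set $D$ of strings with $w(D;\mu_\sigma,J)\leq 1/c$ and a set $F\subseteq U$ with $|F|<k$ such that no $X\in P(C\cup D)$ extending $\sigma$ has its $\ell$-output in $U\setminus F$.
\end{enumerate}
\end{lemma}

Note that $F=\emptyset$ in (b) when $k=1$.

\begin{proof}
Consider the extensions of $\sigma$ that lie in $T$ and have $\ell$-outputs in $U$. Let $E$ be the set of minimal such strings, and let $E_t$ consist of the elements of $E$ of length at most $t$.

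We form a finite network with capacities on its vertices. It has a vertex of capacity $c\,2^{G_J(|\rho|)}\mu_\sigma(\rho)$ for each $\rho$ such that $\sigma\pre\rho\pre\tau$ for some $\tau\in E_t$. It has a separate vertex of capacity $1/k$ for each $u\in U$. Edges of unlimited capacity lead from the source to $\sigma$, from each $\rho$ to its one-bit extensions in the network, from each $\tau\in E_t$ to its $\ell$-output, and from each $u\in U$ to the sink.

Suppose that, for some $t$, the maximum flow is at least $1$. The capacities are rational, so there is a rational flow of value exactly $1$. Give each $\tau\in E_t$ the mass that flows through it, and discard the strings of mass $0$. By Observation \ref{samples}(4), the resulting sample satisfies (a).

Otherwise the max-flow min-cut theorem \cite{ForFul56} gives, for every $t$, sets $D_t$ and $F_t\subseteq U$ with
\[
c\,w(D_t;\mu_\sigma,J)+|F_t|/k<1
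\]
such that each $\tau\in E_t$ has a prefix in $D_t$ or has its $\ell$-output in $F_t$. Pass to a subsequence along which $F_t$ is a fixed set $F$ and $D_t$ converges pointwise to a set $D$. Then $|F|<k$, and $w(D;\mu_\sigma,J)\leq 1/c$ by Fatou's lemma. Each $\tau\in E$ has only finitely many prefixes, so it has a prefix in $D$ or has its $\ell$-output in $F$.

Now let $X\in P(C\cup D)$ extend $\sigma$ and have its $\ell$-output in $U$. All prefixes of $X$ are in $T$, so one of them is in $E$. This prefix avoids $D$, so its $\ell$-output is in $F$. Thus (b) holds.
\end{proof}

\section{Compressing the Output}

In this section we prevent a functional from concentrating information. The first step shows that $d$ bits of budget suffice to save $d$ bits in the description of the output.

\begin{lemma}[selection lemma]\label{select}
Let $\Phi$ be a functional, $J$ a budget, and $\nu$ a sample all of whose base strings have $r$-outputs. There is a sample $\nu'\preceq_{8,J}\nu$ whose base is contained in that of $\nu$ and has at most $2^{r-G_J(r)}$ different $r$-outputs.
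\end{lemma}

\begin{proof}
Let $E$ be the base of $\nu$, let $d=G_J(r)$, and let $M=2^{r-d}$. We place mass on $E$ in $M$ rounds. Each round adds mass $1/M$ to strings that share a single $r$-output. For a prefix $\rho$ of a string in $E$, let $a(\rho)$ be the mass placed so far on extensions of $\rho$. By Observation \ref{samples}(4), it suffices to maintain
\begin{equation}\label{invariant}
a(\rho)\leq 8\cdot 2^{G_J(|\rho|)}\nu(\rho)
\end{equation}
for all such $\rho$.

At the start of a round, call $\rho$ \emph{light} if $\nu(\rho)<2^{-|\rho|-2}$, and call it \emph{full} if $a(\rho)>4\nu(\rho)$. The minimal light strings form a prefix-free set, so their total $\nu$-measure is at most $\frac14$. The same bound holds for the minimal full strings, because the total mass placed is at most $1$. Hence the strings in $E$ with no light or full prefix have total $\nu$-measure at least $\frac12$. Some set $E'$ of these strings shares one $r$-output and has $\nu$-measure at least $2^{-r-1}$. Distribute the new mass over $E'$ in proportion to $\nu$.

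Suppose that $a(\rho)$ increases in this round. Then $\rho$ was neither light nor full. If $|\rho|\geq r$, the increase is at most
\[
2^{r+1}\nu(\rho)/M=2^{d+1}\nu(\rho)\leq 2\cdot 2^{G_J(|\rho|)}\nu(\rho).
\]
If $|\rho|<r$, then, since $G_J$ has increments at most $1$, the increase is at most
\[
1/M=2^{d-r}\leq 2^{G_J(|\rho|)-|\rho|}\leq 4\cdot 2^{G_J(|\rho|)}\nu(\rho).
\]
The previous value of $a(\rho)$ was at most $4\nu(\rho)$, so (\ref{invariant}) holds after the round.
\end{proof}

\begin{lemma}[compression lemma]\label{compress}
Let $C$ be avoidable, let $\Phi$ be a functional, and let $t\in\N$. There is an avoidable $C'\supseteq C$ such that, for every $X\in P(C')$ with $\Phi(X)$ infinite, there exists $r\geq t$ with
\[
K(\Phi(X)\uh r)\leq\varphi(r)+h(r).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{localize}, choose a witness with $w(C;\mu,Z)<\frac1{16}$. Partition $Z$ into budgets $J$, $J'$, and $J''$. For each $\ell$, apply the flow lemma with $\sigma=\lambda$, the budget $J$, $c=2$, $k=1$, and $U=\{0,1\}^\ell$.

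If (b) holds for some $\ell$, let $C'=C\cup D$. Then $w(C';\mu,J)<1$, and $\Phi(X)$ is finite for every $X\in P(C')$, so we are done.

Otherwise (a) holds for every $\ell$. Let $i\in J'$ and $r=r_{i+1}$. By (a), the selection lemma, and Observation \ref{spend}, there is a sample
\[
\nu_i\preceq_{16,J\cup J'}\mu
\]
whose base strings all have $r$-outputs, with at most $2^{r-G_{J'}(r)}$ different values. By Observation \ref{samples}, a search finds such a sample from $i$. Let $\nu_i$ be the first one found. By (\ref{list}) and (\ref{burst}), each of its $r$-outputs $u$ satisfies
\[
K(u)\leq r-G_{J'}(r)+2\log(i+1)+O(1)\leq\varphi(r)+G(r_i)+2\log(i+1)+O(1),
\]
where the constant does not depend on $i$. By (\ref{ri}), we can choose $i\in J'$ so large that $r\geq t$ and this bound is at most $\varphi(r)+h(r)$.

Observation \ref{spend} gives $w(C;\nu_i,J'')<1$, so $C'=C\cup N(\nu_i)$ is avoidable. Every $X\in P(C')$ extends a base string of $\nu_i$, and the lemma follows.
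\end{proof}

\section{Recovering the Input}

Our objective in this section is the following result.

\begin{theorem}\label{dichotomy}
Let $C$ be avoidable, and let $\Phi$ be a functional. There is an avoidable $C'\supseteq C$ such that, for every $X\in P(C')$ with $\Phi(X)$ infinite, either $\Phi(X)$ is computable or $X\leT\Phi(X)$.
\end{theorem}

We first show that any single noncomputable output can be excluded.

\begin{lemma}\label{single}
Let $C$ be avoidable, let $\Phi$ be a functional, and let $Y$ be a noncomputable sequence. There is an avoidable $C'\supseteq C$ such that $\Phi(X)\neq Y$ for all $X\in P(C')$.
\end{lemma}

\begin{proof}
Choose a witness with $w(C;\mu,Z)<\frac12$, and partition $Z$ into budgets $J$ and $J'$. Let $S$ be the set of strings $u$ for which some sample $\nu\preceq_{2,J}\mu$ has $u\pre\Phi(\tau)$ for all its base strings $\tau$. Then $S$ is c.e. Since $Y$ is noncomputable, $S$ is not the set of prefixes of $Y$.

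Suppose that some $u\in S$ is not a prefix of $Y$, and let $\nu$ be a corresponding sample. Then $w(C;\nu,J')<1$, and we take $C'=C\cup N(\nu)$.

Otherwise some prefix $u$ of $Y$ is not in $S$. Apply the flow lemma with $\sigma=\lambda$, the budget $J$, $c=2$, $k=1$, and $U=\{u\}$. Alternative (a) fails, so (b) holds, and we take $C'=C\cup D$. Then $w(C';\mu,J)<1$, and no $X\in P(C')$ has $u\pre\Phi(X)$.
\end{proof}

\begin{definition}
A functional $\Phi$ is \emph{diffuse} over an avoidable set $C$ if, for every avoidable $C'\supseteq C$, the set $\{\Phi(X)\mid X\in P(C')\}$ contains infinitely many infinite sequences.
\end{definition}

A diffuse functional has samples on which no output is likely.

\begin{lemma}\label{spread}
Let $\Phi$ be diffuse over $C$, and let $(\mu,T,Z)$ be a witness for $C$. Let $J$ be a budget, let $k\geq1$, and let $\sigma$ satisfy $\mu(\sigma)>0$ and $w(C;\mu_\sigma,J)<\frac12$. Then, for all sufficiently large $\ell$, alternative (a) of the flow lemma holds with $c=8$ and $U=\{0,1\}^\ell$.
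\end{lemma}

\begin{proof}
A prefix of $\sigma$ in $C$ would contribute at least $1$ to $w(C;\mu_\sigma,J)$. Hence $\sigma$ avoids $C$, so $\sigma\in T$ and the flow lemma applies. Suppose that (b) holds, with sets $D_\ell$ and $F_\ell$, for all $\ell$ in an infinite set $L$.

Partition $J$ into budgets $J'$ and $J''$. By passing to an infinite subset of $L$, we may assume that $D_\ell$ converges pointwise to a set $D$. Then $w(D;\mu_\sigma,J')\leq\frac18$. For each $m$ and all sufficiently large $\ell\in L$, every string in $D_\ell\setminus D$ has length at least $m$, whence
\[
w(D_\ell\setminus D;\mu_\sigma,J')\leq 2^{-G_{J''}(m)}\,w(D_\ell;\mu_\sigma,J)\leq 2^{-G_{J''}(m)}.
\]
These weights therefore tend to $0$. Passing to an infinite subset once more, we may assume that their sum over $\ell\in L$ is at most $\frac18$. The set
\[
C'=C\cup N(\mu_\sigma)\cup\bigcup_{\ell\in L}D_\ell
\]
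then has $w(C';\mu_\sigma,J')<\frac12+\frac18+\frac18$, so it is avoidable.

Every $X\in P(C')$ extends $\sigma$. If $\Phi(X)$ is infinite, it follows that $\Phi(X)\uh\ell\in F_\ell$ for all $\ell\in L$. Any $k$ distinct sequences have distinct prefixes of all large lengths, and $|F_\ell|<k$. So $\Phi$ takes fewer than $k$ infinite values on $P(C')$, which contradicts diffuseness.
\end{proof}

\begin{definition}
A sample \emph{reveals $m$ bits} through $\Phi$ if its base strings have length at least $m$, and $\tau\uh m=\tau'\uh m$ holds for all base strings $\tau,\tau'$ such that $\Phi(\tau)\pre\Phi(\tau')$.
\end{definition}

The next lemma is the central step. It is essential that the constant $2$ in its conclusion does not depend on $m$.

\begin{lemma}[revealing lemma]\label{reveal}
Let $\Phi$ be diffuse over $C$, and let $(\mu,T,Z)$ be a witness for $C$. Let $\kappa$ be a sample and $J$ a budget with $w(C;\kappa,J)<\frac14$. For every $m\in\N$, there is a sample $\nu\preceq_{2,J}\kappa$ that refines $\kappa$ and reveals $m$ bits through $\Phi$.
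\end{lemma}

\begin{proof}
Partition $J$ into budgets $J'$ and $J''$. Choose $r\geq m$, at least as large as the length of each base string of $\kappa$, such that
\begin{equation}\label{delay}
G_{J''}(r)\geq m+4.
\end{equation}
Then $\kappa=\sum_\sigma\kappa(\sigma)\mu_\sigma$, where $\sigma$ ranges over the strings of length $r$ with $\kappa(\sigma)>0$. Let $S$ consist of those $\sigma$ that satisfy $w(C;\mu_\sigma,J')<\frac12$, and let $\gamma=\sum_{\sigma\in S}\kappa(\sigma)$. Linearity of the weight and Markov's inequality give $\gamma\geq\frac12$.

Let $k=2^{r+2m+3}$. Since $S$ is finite, Lemma \ref{spread} gives a single $\ell$ and, for each $\sigma\in S$, a sample $\alpha^\sigma\preceq_{8,J'}\mu_\sigma$ with the following properties. Its base strings extend $\sigma$ and have $\ell$-outputs, and each $\ell$-output has mass at most $1/k$.

Choose a coloring $\chi:\{0,1\}^\ell\to\{0,1\}^m$ uniformly at random. Say that a base string $\tau$ \emph{matches} if $\chi(\Phi(\tau)\uh\ell)=\tau\uh m$. Fix $\sigma\in S$, and let $q_u$ be the mass of the $\ell$-output $u$ under $\alpha^\sigma$. The matching base strings of $\alpha^\sigma$ have total mass
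\[
\sum_{u\,:\,\chi(u)=\sigma\uh m}q_u.
\]
This random variable has mean $2^{-m}$ and variance at most $\sum_u q_u^2\leq 1/k$. By Chebyshev's inequality, it is less than $2^{-m-1}$ with probability at most $2^{2m+2}/k=2^{-r-1}$. As $|S|\leq 2^r$, we can fix $\chi$ so that the matching mass is at least $2^{-m-1}$ for every $\sigma\in S$.

Let $\beta^\sigma$ be $\alpha^\sigma$ conditioned on its matching base strings. By (\ref{delay}), for all $\rho$ with $|\rho|\geq r$,
\begin{equation}\label{beta}
\beta^\sigma(\rho)\leq 2^{m+1}\alpha^\sigma(\rho)\leq 2^{m+4+G_{J'}(|\rho|)}\mu_\sigma(\rho)\leq 2^{G_J(|\rho|)}\mu_\sigma(\rho).
\end{equation}
Now let
\[
\nu=\frac1\gamma\sum_{\sigma\in S}\kappa(\sigma)\beta^\sigma.
\]
This is a sample that refines $\kappa$. If $|\rho|\leq r$, then $\nu(\rho)\leq 2\kappa(\rho)$. If $|\rho|>r$, then (\ref{beta}) gives $\nu(\rho)\leq 2\cdot2^{G_J(|\rho|)}\kappa(\rho)$. Hence $\nu\preceq_{2,J}\kappa$.

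Finally, let $\tau$ and $\tau'$ be base strings of $\nu$ with $\Phi(\tau)\pre\Phi(\tau')$. They have the same $\ell$-output, and both match, so $\tau\uh m=\tau'\uh m$.
\end{proof}

We now apply the revealing lemma infinitely often. Since $C$ need not be c.e., we cannot tell where its hypothesis holds. We therefore run a separate search above each string, and show afterwards that the strings where the search fails have small weight.

\begin{lemma}[inversion lemma]\label{invert}
If $\Phi$ is diffuse over $C$, then there is an avoidable $C'\supseteq C$ such that $X\leT\Phi(X)$ for every $X\in P(C')$ with $\Phi(X)$ infinite.
\end{lemma}

\begin{proof}
Choose a witness $(\mu,T,Z)$ with $\epsilon=w(C;\mu,Z)<\frac16$. All samples below are taken with respect to this witness. Partition $Z$ into uniformly computable budgets $Z',Z'',J_0,J_1,\ldots$, and choose a computable sequence $0=m_0<m_1<\cdots$ with
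\begin{equation}\label{mk}
G_{Z''}(m_k)\geq k\qquad\text{for all }k.
\end{equation}

\emph{The construction.} We define \emph{active} strings by recursion. Each active string $\sigma$ has length $m_k$ for some $k$. It comes with a rational $a(\sigma)>0$ and a sample $\kappa^\sigma$ whose base strings extend $\sigma$. The string $\lambda$ is active, with $a(\lambda)=1$ and $\kappa^\lambda=\mu$.

Given an active $\sigma$ of length $m_k$, search for a sample
\begin{equation}\label{search}
\nu^\sigma\preceq_{2,J_k}\kappa^\sigma
\end{equation}
that refines $\kappa^\sigma$ and reveals $m_{k+1}$ bits through $\Phi$. This search is effective by Observation \ref{samples}. If it never ends, we say that $\sigma$ \emph{stalls}. Otherwise let $\nu^\sigma$ be the first sample found. Each $\tau$ of length $m_{k+1}$ with $\nu^\sigma(\tau)>0$ then becomes active. We set $a(\tau)=a(\sigma)\nu^\sigma(\tau)$, and we let $\kappa^\tau$ be $\nu^\sigma$ conditioned on extending $\tau$. This is a sample, because the base strings of $\nu^\sigma$ have length at least $m_{k+1}$.

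Define a measure $\mu'$ as follows. If $\sigma$ is active, has length $m_k$, and does not stall, let $\mu'(\rho)=a(\sigma)\nu^\sigma(\rho)$ for all extensions $\rho$ of $\sigma$ with $|\rho|\leq m_{k+1}$. If $\sigma$ stalls, let $\mu'(\rho)=a(\sigma)\kappa^\sigma(\rho)$ for all extensions $\rho$ of $\sigma$. Let $\mu'$ be $0$ on all other strings. These rules agree at each active string $\sigma$, where they give $\mu'(\sigma)=a(\sigma)$.

Let $D$ be the set of strings that stall and avoid $C$, and let
\[
C'=C\cup D\cup N(\mu').
\]

\emph{The set $C'$ is avoidable.} Let $T'$ be the set of strings with no proper prefix that stalls. If we run the construction along the proper prefixes of a string $\rho$, it terminates exactly when $\rho\in T'$, and it then yields $\mu'(\rho)$. So $T'$ is c.e.\ and closed under prefixes, and $\mu'$ is computable on $T'$. Every string that avoids $C\cup D$ is in $T'$. It remains to bound $w(C';\mu',Z')$.

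Write $H_k=G_{J_0}+\cdots+G_{J_{k-1}}$. If $\tau$ is made active by $\sigma$ and $\tau\pre\rho$, then $a(\tau)\kappa^\tau(\rho)=a(\sigma)\nu^\sigma(\rho)$. Induction on $k$, using (\ref{search}), therefore gives
\begin{equation}\label{dominate}
a(\sigma)\kappa^\sigma(\rho)\leq 2^{k+H_k(|\rho|)}\mu(\rho)
\end{equation}
for every active $\sigma$ of length $m_k$ and every extension $\rho$ of $\sigma$.

Suppose that $\mu'(\rho)>0$, and let $m_k$ be the length of the longest active prefix of $\rho$. By (\ref{search}), (\ref{dominate}), and (\ref{mk}),
\[
\mu'(\rho)\leq 2^{k+1+H_{k+1}(|\rho|)}\mu(\rho)\leq 2\cdot 2^{G_{Z\setminus Z'}(|\rho|)}\mu(\rho).
\]
It follows by Observation \ref{spend} that $w(C;\mu',Z')\leq2\epsilon$.

Next let $\sigma\in D$ have length $m_k$. Since $\sigma$ stalls, the revealing lemma tells us that $w(C;\kappa^\sigma,J_k)\geq\frac14$. Since $\sigma$ avoids $C$, only extensions of $\sigma$ contribute to this weight. By (\ref{dominate}) and (\ref{mk}),
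\begin{align*}
\mu'(\sigma)\,2^{G_{Z'}(m_k)}
&\leq 4\sum_{\rho\in C,\ \sigma\pre\rho}a(\sigma)\kappa^\sigma(\rho)\,2^{G_{J_k}(|\rho|)+G_{Z'}(|\rho|)}\\
&\leq 4\sum_{\rho\in C,\ \sigma\pre\rho}\mu(\rho)\,2^{G_Z(|\rho|)}.
\end{align*}
A string that stalls has no active proper extension, so $D$ is prefix-free. Summing over $D$ gives $w(D;\mu',Z')\leq4\epsilon$. Hence $w(C';\mu',Z')\leq6\epsilon<1$, and $(\mu',T',Z')$ is a witness for $C'$.

\emph{The input can be recovered.} Let $X\in P(C')$ with $\Phi(X)$ infinite. No prefix of $X$ stalls, and every prefix has positive $\mu'$-measure, so each $X\uh m_k$ is active. We show how to compute $X\uh m_{k+1}$ from $\sigma=X\uh m_k$ and $\Phi(X)$.

First compute $\nu^\sigma$ by running the construction along $\sigma$. By (\ref{search}), later stages give no mass to an extension of $\sigma$ that has $\nu^\sigma$-measure $0$. So $X$ avoids $N(\nu^\sigma)$, and it extends a base string $\tau$ of $\nu^\sigma$. In particular, $\Phi(\tau)\pre\Phi(X)$. Now use $\Phi(X)$ to find any base string $\tau'$ of $\nu^\sigma$ with $\Phi(\tau')\pre\Phi(X)$. One of $\Phi(\tau)$ and $\Phi(\tau')$ is a prefix of the other. Since $\nu^\sigma$ reveals $m_{k+1}$ bits,
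\[
\tau'\uh m_{k+1}=\tau\uh m_{k+1}=X\uh m_{k+1}.
\]
This procedure is uniform in $k$, so $X\leT\Phi(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
If $\Phi$ is diffuse over $C$, apply the inversion lemma. Otherwise there is an avoidable $C''\supseteq C$ such that $\Phi$ takes only finitely many infinite values on $P(C'')$. Starting from $C''$, apply Lemma \ref{single} in turn to each of these values that is noncomputable.
\end{proof}

\section{Unrestricted Data Processing}

We can now prove our main theorem. Its two conclusions apply in particular to $y=f(x)$, where $f$ is any total or partial computable function that is defined at $x$.

\begin{theorem}[main theorem]\label{main}
Let $n\geq1$, let $s\in[0,n]$ be computable, and let $A$ be an oracle. There is a noncomputable point $x\in[0,1]^n$ with $dim^A(x)=dim(x)=s$ such that, for every $k\geq1$ and every $y\in\R^k$ with $y\leT x$,
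\begin{enumerate}
\item $dim(y)\leq\frac{k}{n}\,dim(x)$, and
\item either $y$ is computable or $x\leT y$.
\end{enumerate}
\end{theorem}

The factor $k/n$ is optimal: by (\ref{rep}), it is attained by regrouping the digits of $x$ into $k$ coordinates. We obtain Theorem \ref{main} from the following more precise result.

\begin{theorem}\label{seq}
Let $\varphi$ be a profile, $h$ an order, and $A$ an oracle. There is a sequence $X$ with the following properties.
\begin{enumerate}
\item $K^A(X\uh r)\geq\varphi(r)$ for all $r$.
\item Every sequence $Y\leT X$ satisfies $K(Y\uh r)\leq\varphi(r)+h(r)$ for infinitely many $r$.
\item $X$ has minimal degree.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $C_0=\{\sigma\mid K^A(\sigma)<\varphi(|\sigma|)\}$, and let $\mu$ be the uniform measure. The Kraft inequality gives
\[
w(C_0;\mu,\N)=\sum_{\sigma\in C_0}2^{-\varphi(|\sigma|)}\leq\sum_{\sigma\in C_0}2^{-K^A(\sigma)-1}\leq\frac12,
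\]
so $(\mu,\{0,1\}^*,\N)$ is a witness for $C_0$.

List all pairs consisting of a functional and a natural number as $(\Phi_j,t_j)$, for $j\in\N$. Given an avoidable $C_j$, apply the compression lemma with $\Phi_j$ and $t_j$, and then apply Theorem \ref{dichotomy} with $\Phi_j$. Call the resulting avoidable set $C_{j+1}$. The sets $P(C_j)$ are nonempty, compact, and decreasing, so some $X$ lies in all of them.

Property 1 holds because $X$ avoids $C_0$, and property 2 holds by the compression lemma. By Theorem \ref{dichotomy}, every noncomputable $Y\leT X$ computes $X$. It remains to see that $X$ is not computable. If it were, then the least $r$ with $\varphi(r)=j$ would satisfy $K^A(X\uh r)\leq2\log(j+1)+O(1)$. This contradicts property 1 for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h(r)=\lfloor\log(r+1)\rfloor$, and let
\[
\varphi(r)=
\begin{cases}
h(r)&\text{if }s=0,\\
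\lfloor sr/n\rfloor&\text{if }0<s<n,\\
r-h(r)&\text{if }s=n.
\end{cases}
\]
Then $\varphi$ is a profile, and $\varphi(r)/r\to s/n$. Let $X$ be as in Theorem \ref{seq}, and let $x\in[0,1]^n$ be the point whose interleaved binary expansions form $X$. Property 1 and (\ref{rep}) give $dim^A(x)\geq s$. If $y\in\R^k$ and $y\leT x$, then property 2 and (\ref{rep}) give $dim(y)\leq ks/n$. Taking $y=x$, we get $s\leq dim^A(x)\leq dim(x)\leq s$. The remaining assertions are property 3.
\end{proof}

\section{Applications}

Because the oracle in Theorem \ref{main} is arbitrary, the theorem has a classical geometric consequence.

\begin{corollary}\label{hausdorff}
For each computable $s\in[0,n]$, let $E_s$ be the set of points in $\R^n$ that have minimal degree and compute no point of $\R^n$ of dimension greater than $s$. Then $dim_H(E_s)=s$. In particular, the points of minimal degree in $\R^n$ have Hausdorff dimension $n$.
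\end{corollary}

\begin{proof}
Every $x\in E_s$ has $dim(x)\leq s$. For each oracle $A$, Theorem \ref{main} gives a point $x\in E_s$ with $dim^A(x)=s$. Now apply (\ref{pts}).
\end{proof}

We next return to mutual dimension. A single minimal degree has room for pairs whose mutual dimensions range from $0$ to $1$.

\begin{corollary}\label{mutual}
There is a minimal degree that contains, for every rational $\beta\in[0,1]$, reals $u$ and $v$ with
\[
dim(u)=dim(v)=1\quad\text{and}\quad mdim(u:v)=Mdim(u:v)=\beta.
\]
\end{corollary}

\begin{proof}
Let $(u,b)$ be a point given by Theorem \ref{main} with $n=s=2$. Fix a periodic set of positions of density $\beta$. Let $v$ have the digits of $u$ at these positions and the digits of $b$ elsewhere. The first $r$ digits of $u$ and $b$ together have complexity $2r-o(r)$. Hence any periodic selection of these digits is also incompressible up to $o(r)$. By (\ref{rep}), the dimension and the strong dimension are both $1$ for $u$ and for $v$, and both $2-\beta$ for $(u,v)$. By (\ref{mdim}), both mutual dimensions equal $\beta$. Finally, $u$ and $v$ are noncomputable and computable from $(u,b)$, so they lie in its degree.
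\end{proof}

In the sense of mutual dimension, every point of full dimension in the plane has independent coordinates. One might hope for a notion of independence that keeps some form of this property and also survives all computable processing. There is no such notion.

\begin{corollary}\label{independence}
Let $\perp$ be a relation between points of Euclidean spaces with the following properties.
\begin{enumerate}
\item If $u\perp v$, $u'\leT u$, and $v'\leT v$, then $u'\perp v'$.
\item No real $u$ of dimension $1$ satisfies $u\perp u$.
\end{enumerate}
Then the points of $\R^n$ that compute no noncomputable $u$ and $v$ with $u\perp v$ form a set of Hausdorff dimension $n$.
\end{corollary}

\begin{proof}
Given $A$, let $x$ be as in Theorem \ref{main} with $s=n$. Its first coordinate $x_1$ has dimension $1$. If $u,v\leT x$ are noncomputable, then each of them computes $x_1$, so $u\perp v$ would imply $x_1\perp x_1$. Thus $x$ is in the set in question, and (\ref{pts}) applies.
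\end{proof}

Our last application concerns the earlier constructions of minimal degrees. Let $e^A(i)$ be the output, if there is one, of the $i^{th}$ program with oracle $A$ on input $i$. A function $g:\N\to\N$ is \emph{diagonally noncomputable} relative to $A$ if $g(i)\neq e^A(i)$ whenever $e^A(i)$ is defined. The bounds on such functions of minimal degree in \cite{KumLew09,KhaMil17,Liu20} grow at least doubly exponentially. A quadratic bound suffices.

\begin{corollary}\label{dnc}
For every oracle $A$, there is a function $g$ of minimal degree that is diagonally noncomputable relative to $A$ and satisfies $g(i)<(i+2)^2$ for all $i$.
\end{corollary}

\begin{proof}
Let $X$ be as in Theorem \ref{seq} for $\varphi(r)=r-\lfloor\frac12\log(r+1)\rfloor$. Cut $X$ into consecutive blocks of lengths $b_i=\lfloor2\log(i+2)\rfloor$, and let $p_i=b_0+\cdots+b_i$. Let $g(i)$ be the number written in the $i^{th}$ block. If $g(i)=e^A(i)$, then this block can be computed from $A$ and $i$, so
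\[
K^A(X\uh p_i)\leq p_i-b_i+K(i)+O(1)\leq p_i-\log i+O(\log\log i).
\]
On the other hand, $\varphi(p_i)\geq p_i-\frac12\log i-O(\log\log i)$. So $g(i)=e^A(i)$ for only finitely many $i$. Replace each of these values with a different value in $\{0,1\}$. The resulting function has the same degree as $X$.
\end{proof}

\section{Conclusion}

Dimension and mutual dimension describe how much information a point holds at each precision, and how that information is shared among its coordinates. Our results show that they do not guarantee that any computation can concentrate this information or separate a proper part of it, even when the point is within a slowly growing computable margin of being random.

Two questions remain. Our searches use the computability of $s$, and we do not know whether Theorem \ref{main} holds for every real $s\in[0,n]$. We also do not know whether the quadratic bound in Corollary \ref{dnc} can be replaced by an arbitrary order with values at least $2$.

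\end{document}
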